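\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{theoremI}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\out}{\Gamma^{\mathrm{out}}}
\numberwithin{equation}{section}

\begin{document}

\title{Finite trees and box crossings for planar local rules\\ with a quarter-turn symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random plane graphs generated from i.i.d.\ data by a rule that commutes with the integer translations and with the rotation by a quarter turn. Our first result concerns rules of finite range that draw a bounded number of segments in each unit square. For every such rule we prove a Russo--Seymour--Welsh type estimate at all scales, which shows that an unbounded component and an unbounded face never coexist. In particular, a forest generated in this way has only finite trees, and a self-dual percolation generated in this way has the box-crossing property. We assume neither positive association, nor finite energy, nor reflection symmetry. Our second result allows arbitrary range: if the rule generates a forest all of whose trees are infinite, then its coding radius has infinite second moment, and the exponent $2$ is optimal. The proofs fold the input onto a sphere with three cone points, close all interfaces by a deterministic argument, and unfold by Jensen's inequality.
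\end{abstract}

\noindent\textbf{MSC2020:} 60K35, 60D05.\\
\textbf{Keywords:} random forests, percolation without FKG, block factors, planar topology.

\section{Introduction}

Let $F$ be a random plane graph built from independent data. Precisely, identify $\R^2$ with $\mathbb C$, and write $\Lambda_t:=[-t,t]^2$ and $Q_v:=v+\Lambda_{1/2}$ for $v\in\Z^2$. A \emph{plane graph} is a set $F\subset\R^2$ that meets each unit square $Q_v$ in a finite union of closed segments, single points being allowed. Its \emph{faces} are the connected components of $\R^2\setminus F$. It is a \emph{forest} if it contains no Jordan curve, in which case all its faces are unbounded.

The data form an i.i.d.\ family $U=(U_v)_{v\in\Z^2}$ with values in a standard Borel space. We fix a bijection $\iota$ of this space that preserves the law of $U_0$ and satisfies $\iota^4=\mathrm{id}$. The isometry $h(x)=i^kx+w$, with $w\in\Z^2$, then acts on the data by $(hU)_{h(v)}:=\iota^kU_v$. For instance, $U_v$ may consist of labels on the four half-edges at $v$, or of a Poisson process in $Q_v$, with $\iota$ the obvious rotation. The \emph{coding radius} $R_v\in\Z_+\cup\{\infty\}$ is the least $n$ such that the conditional law of $F\cap Q_v$, given $(U_w)_{|w-v|_\infty\leq n}$, is a Dirac mass.

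Garcia-Sanchez \cite{GS} classified the numbers $(N_0,N_1,N_2)$ of finite, one-ended and two-ended trees that a stationary planar forest of finite edge intensity can have. He asked which general hypotheses decide between the possibilities. The standard examples with infinite trees are of two kinds. Drainage networks are generated locally, but they have a preferred direction. Uniform and minimal spanning trees are symmetric, but they are not generated locally. We show that this division is forced, using the following hypotheses.

\begin{assumption}\label{a1}
\textbf{Symmetry.} The graph $F=F(U)$ is a measurable function of the data, and $F(hU)=hF(U)$ almost surely for every $h(x)=i^kx+w$ with $w\in\Z^2$.
\end{assumption}

\begin{assumption}\label{a2}
There are constants $r$ and $M$ such that, almost surely:
\begin{itemize}
\item \textbf{Finite range.} $R_0\leq r$.
\item \textbf{Bounded complexity.} $F\cap Q_0$ is a union of at most $M$ segments.
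\end{itemize}
\end{assumption}

Bounded complexity is automatic for subgraphs of a periodic lattice. After an independent uniform shift, a forest satisfying both assumptions belongs to the setting of \cite{GS}.

\subsection*{Main results}

The first theorem applies to all plane graphs, and not only to forests.

\begin{theoremI}\label{t1}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. For every $\varepsilon\in(0,1)$ there are $c>0$ and $n_0$, depending only on $(\varepsilon,r,M)$, such that for all $n\geq n_0$, with probability at least $c$,
\begin{itemize}
\item either every component of $F$ meeting $\Lambda_n$ has diameter at most $\varepsilon n$,
\item or every face of $F$ meeting $\Lambda_n$ has diameter at most $\varepsilon n$.
\end{itemize}
Moreover, there are $C,\alpha>0$, depending only on $(r,M)$, such that for $1\leq n\leq N$,
\begin{equation}\label{arm}
\P(\text{both $F$ and $\R^2\setminus F$ contain a path from $\Lambda_n$ to $\partial\Lambda_N$})\leq C(n/N)^\alpha .
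\end{equation}
In particular, an unbounded component and an unbounded face almost surely do not coexist. If $F$ is a forest, then $N_1=N_2=0$ almost surely.
\end{theoremI}

The quarter turn cannot be replaced by a half-turn, even together with the reflections in both axes. The second theorem measures how far from local a symmetric rule must be in order to make all trees infinite.

\begin{theoremI}\label{t2}
Suppose that Assumption \ref{a1} holds, and that $F$ is almost surely non-empty with all its components and all its faces unbounded. This is the case for a non-empty forest with $N_0=0$. Then
\[\liminf_{n\to\infty}n^2\,\P(R_0>n)\geq10^{-6},\]
so that $\E[R_0^2]=\infty$. The exponent is optimal: some spanning forest of $\Z^2$ with $N_0=0$ satisfies Assumption \ref{a1} and $\P(R_0>n)\leq Cn^{-2}(\log n)^2$ for $n\geq2$.
\end{theoremI}

Theorem \ref{t2} needs no bound on complexity. It therefore applies to every non-crossing straight-line spanning tree of the planar Poisson process that is an isometry-equivariant factor and has finitely many edges meeting each bounded set.

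Forests never have finite energy, and our graphs need not satisfy any correlation inequality. The usual ways of modifying or gluing paths are thus unavailable, and the proof rests on three other steps.

First, the expected number of interfaces crossing an annulus is bounded uniformly in the scale (Proposition \ref{tight}). Second, we make the input periodic and rotation invariant, except in small cores around the centres of rotation. Each core may be turned independently of the others, and a deterministic result (Theorem \ref{t3}) shows that some way of turning them closes every interface. Third, the folded input is singular with respect to the true one, but it has the correct law in each small window. A pattern of connections described by boundedly many windows can then be transferred to the true input at a bounded cost (Proposition \ref{fold}).

\begin{remark}
We do not know whether Theorem \ref{t1} survives when $r$ and $M$ are replaced by random variables with light tails. Most Poisson models are therefore covered by Theorem \ref{t2} only. The transfer also uses the underlying i.i.d.\ data, so it does not treat general finitely dependent processes.
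\end{remark}

\subsection*{Higher dimensions}

The obstruction is planar. In $\R^3$, take a generic periodic polygonal line, together with its images under the integer translations and the rotations of the cube. Two generic curves in $\R^3$ do not meet. We thus obtain a deterministic, symmetric forest with $N_2=\infty$.

\subsection*{An application to percolation}

Consider a bond percolation on $\Z^2$, and let $F$ be the union of the sites and the open edges. The faces of $F$ correspond to the dual clusters.

\begin{corollary}\label{cor}
Suppose that the percolation is given by a finite-range rule satisfying Assumption \ref{a1}. Then an infinite open cluster and an infinite dual cluster almost surely do not coexist. If the law is also self-dual, then all clusters are finite, and for every $\rho>0$ the probability of an open horizontal crossing of $[0,\rho n]\times[0,n]$ stays bounded away from $0$ and $1$ as $n\to\infty$.
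\end{corollary}

Indeed, under self-duality the two alternatives of Theorem \ref{t1} are images of each other, up to a shift. After adjusting $n$ and $\varepsilon$, each of them has probability bounded below. When all clusters of one type that meet a rectangle are shorter than both its sides, the other type crosses it in both directions. Finiteness of the clusters follows from non-coexistence, ergodicity and self-duality.

\subsection*{Other related works}

Non-coexistence is classical for positively associated models \cite{Harris,GKR,Sheffield}. K\"ohler-Schindler and Tassion \cite{KST} proved the Russo--Seymour--Welsh theorem assuming only positive association and the symmetries of the square lattice. Without positive association, H\"aggstr\"om and Mester \cite{HM} showed that stationarity and finite energy do not prevent coexistence. Their examples have long-range dependence. Klausen and Kravitz \cite{KK} obtained non-coexistence in the half-plane under finite energy and a condition on the number of infinite clusters. Beffara and Gayet \cite{BG} proved box crossing for Markov fields close to a product measure. Muirhead, Rivera and Vanneuville \cite{MRV} treated Gaussian fields at non-critical levels by sprinkling. For forests, Coupier, Dereudre and Le Stum \cite{CDL} excluded percolation in Poisson graphs of out-degree one, under hypotheses that allow loops to be created by local modification. We know of no earlier theorem that derives non-coexistence from locality and rotational symmetry alone.

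Equivariant one-ended trees on the Poisson process were constructed by Holroyd and Peres \cite{HP}, and our example adapts their use of nested clumps. Holroyd, Schramm and Wilson \cite{HSW} found a second-moment obstruction similar to Theorem \ref{t2} for $3$-colourings of $\Z^2$. Three of our tools are classical: the exploration of lowest crossings, the compactness of curves of bounded tortuosity \cite{AB}, and the convexity argument that counts complete partite hypergraphs \cite{Erdos}. We prove the versions that we need.

\subsection*{Structure of the paper}

Section \ref{s2} replaces $F$ by its contour and bounds the number of crossings. Section \ref{s3} describes the folding. Section \ref{s4} derives Theorem \ref{t1} and the lower bound in Theorem \ref{t2}, and Section \ref{s5} gives the examples. The deterministic Theorem \ref{t3} is proved last, in Section \ref{s6}.

\section{Contours and crossings}\label{s2}

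A \emph{curve system} is a plane graph that is a one-dimensional manifold without boundary. Its components, called \emph{curves}, are polygonal loops or bi-infinite polygonal lines. An \emph{arc} is a homeomorphic image of $[0,1]$.

\begin{definition}[Contour]
Cut each $Q_v$ along the lines supporting the maximal non-degenerate segments of $F\cap Q_v$, and along the horizontal and vertical lines through their endpoints and through the isolated points. Take as vertices the corners of all the resulting convex pieces. This gives a polygonal complex containing $F$ as a subcomplex. On its barycentric subdivision, let $u$ be the piecewise affine function equal to $1$ at the vertices lying in $F$ and to $0$ at the others. The \emph{contour} of $F$ is $\Gamma:=\{u=1/2\}$.
\end{definition}

The contour is a curve system, and $F=\{u=1\}$. The construction commutes with the isometries of Assumption \ref{a1}. The set $\Gamma\cap Q_v$ is determined by $F$ in the nine unit squares meeting $Q_v$. If $F$ satisfies Assumption \ref{a2}, then so does $\Gamma$, with constants depending only on $(r,M)$.

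\begin{lemma}\label{sea}
Suppose that every curve of $\Gamma$ meeting $\Lambda_{n+2}$ has diameter at most $d$. Then either every component of $F$ meeting $\Lambda_n$ has diameter at most $d$, or every face meeting $\Lambda_n$ has diameter at most $d+4$.
\end{lemma}

\begin{proof}
These curves bound finitely many closed discs, any two of which are nested or disjoint. Let $S$ be $\Lambda_{n+2}$ with the discs removed. Any two points of $S$ are joined by a path avoiding $\Gamma$: follow the segment between them, and go round each maximal disc just outside its boundary. Hence $u-1/2$ has constant sign on $S$.

If $u<1/2$ on $S$, then each component of $F$ meeting $\Lambda_n$ meets a disc. It avoids $\Gamma$, so it lies in that disc. Suppose instead that $u>1/2$ on $S$. The linear retraction of $\{u<1\}$ onto $\{u=0\}$ moves each point within its triangle, hence by less than $2$. It maps a face meeting $\Lambda_n$ to a connected subset of $\{u=0\}$ meeting $\Lambda_{n+2}$, and this subset lies in a disc.
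\end{proof}

In the rest of this section, $\Gamma$ is any curve system satisfying Assumptions \ref{a1} and \ref{a2}. Let $Q$ be a closed square of any orientation, with two opposite sides called left and right. A \emph{crossing} of $Q$ is an arc of $\Gamma$ that has one endpoint in the relative interior of each of these sides, and otherwise lies in the interior $Q^\circ$. It is the closure of a component of $\Gamma\cap Q^\circ$. Let $H(Q)$ be the number of crossings.

\begin{lemma}\label{square}
If $Q$ is centred at a point of $\Z^2$, then $\E[H(Q)]\leq b:=M(2r+5)^2$.
\end{lemma}

\begin{proof}
Write $H=H(Q)$. A crossing from left to right and a crossing from top to bottom would meet in $Q^\circ$, and so would coincide, which is absurd. The quarter turn about the centre of $Q$ exchanges the two events. Therefore $\P(H\geq1)\leq1/2$.

Order the crossings $\alpha_1,\alpha_2,\dots$ from bottom to top. On $\{H\geq j\}$, let $D_j$ be the closed part of $Q$ below $\alpha_j$, and let $S:=\{v:Q_v\cap D_j\neq\emptyset\}$. For each fixed $S_0$, the event $\{H\geq j,\ S=S_0\}$ is determined by $\Gamma$ in the squares $Q_v$ with $v\in S_0$.

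Suppose that $H\geq j+b$. We claim that $\alpha_{j+b}$ meets no $Q_w$ with $w$ within $\ell^\infty$-distance $2r$ of $S$. Otherwise some segment in $Q$, of $\ell^\infty$-length at most $2r+1$, joins $D_j$ to $\alpha_{j+b}$. It meets the $b+1$ crossings $\alpha_j,\dots,\alpha_{j+b}$. A small neighbourhood of this segment is covered by $(2r+5)^2$ unit squares, in which $\Gamma$ consists of at most $b$ segments. Since $Q$ is convex, each of these overlaps at most one crossing. This contradiction proves the claim.

The existence of a crossing that avoids all these squares $Q_w$, for $S=S_0$, is independent of $\{H\geq j,\ S=S_0\}$ and has probability at most $1/2$. Summing over $S_0$ gives $\P(H\geq j+b)\leq\P(H\geq j)/2$. Hence $\E[H]\leq b\sum_{k\geq0}2^{-k-1}=b$.
\end{proof}

To pass from squares to arbitrary shapes, we use a deterministic lemma. Call a polygonal arc \emph{tame} if it lies in $\Lambda_2$, has diameter $1$, and for each $j\geq1$ contains at most $50\cdot8^j$ disjoint subarcs of diameter at least $2^{-j}$.

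\begin{lemma}\label{tame}
There are $\eta>0$ and finitely many squares $Q^1,\dots,Q^\ell$ with the following property. For every tame arc there is an index $k$ such that the arc contains a crossing of $Q^k+x$ for all $|x|\leq\eta$.
\end{lemma}

\begin{proof}
Cutting a tame arc greedily gives at most $n_j:=100\cdot8^j+1$ consecutive pieces of diameter at most $2^{-j}$, since alternate pieces are disjoint. Spread a mass $2^{-j}/n_j$ uniformly on each piece, and sum over $j$. The total mass is at most $1$. Parametrize the arc by this mass, extending it by a constant to $[0,1]$. A time interval shorter than $2^{-j}/n_j$ then has an image of diameter at most $2^{1-j}$. By the Arzel\`a--Ascoli theorem, the tame arcs lie in a compact set $\mathcal K$ of continuous paths of diameter $1$.

Let $\gamma\in\mathcal K$. Choose $s<t$ with $|\gamma(t)-\gamma(s)|=1$ and with $t-s$ minimal, and put $e:=\gamma(t)-\gamma(s)$. No other pair of times in $[s,t]$ gives points at distance $1$. Hence the width $w$ of $\gamma([s,t])$ in the direction perpendicular to $e$ is less than $1$.

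Choose a square of side $(1+w)/2$ with two sides parallel to $e$, such that $\gamma([s,t])$ stays strictly between the lines of these two sides, while $\gamma(s)$ and $\gamma(t)$ lie strictly beyond the lines of the other two. Every path close enough to $\gamma$ crosses every small translate of this square. Compactness of $\mathcal K$ concludes the proof.
\end{proof}

For $s>0$ and $A\subset\R^2$, let $n(s,A)$ be the largest number of disjoint arcs of $\Gamma\cap A$ with diameter at least $s$.

\begin{proposition}\label{tight}
There is a constant $C(r,M)$ such that $\E[n(m,\Lambda_{3m/2})]\leq C(r,M)$ for all integers $m\geq2$.
\end{proposition}

\begin{proof}
For $S\in\{1,2,4,\dots\}$, set $\kappa(S):=\E[n(S,\Lambda_{2S})]$. The length of $\Gamma\cap\Lambda_{2S}$ is at most $40MS^2$, so $\kappa(S)\leq40MS$. An arc of diameter $s$ lies in $z+\Lambda_{2s}$ for some $z\in s\Z^2$ near it. Therefore
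\begin{equation}\label{cover}
\E[n(2^{-j}S,\Lambda_{2S})]\leq25\cdot4^j\,\kappa(2^{-j}S)\qquad\text{when }1\leq2^j\leq S.
\end{equation}

Fix a scale $S_0$, and let $S$ maximize $\kappa$ among the dyadic scales up to $S_0$. We bound $\kappa(S)$ independently of $S_0$. We may assume that $\kappa(S)\geq2M$ and $S\geq1/\eta$, since otherwise $\kappa(S)\leq\max(2M,40M/\eta)$. Then
\begin{equation}\label{doubling}
\E[n(2^{-j}S,\Lambda_{2S})]\leq25\cdot4^j\,\kappa(S)\qquad\text{for all }j\geq1.
\end{equation}
For $2^j\leq S$, this follows from \eqref{cover} and maximality. For $2^j>S$, the length bound gives $n(2^{-j}S,\Lambda_{2S})\leq40MS2^j\leq40M4^j$.

Choose $|x_k|\leq\eta$ such that $S(Q^k+x_k)$ is centred at a point of $\Z^2$. Take $n(S,\Lambda_{2S})$ disjoint arcs of diameter exactly $S$ in $\Lambda_{2S}$, and rescale them by $1/S$. Each tame one yields a crossing, by Lemma \ref{tame}. Each of the others contains more than $50\cdot8^j$ disjoint subarcs of diameter at least $2^{-j}$, for some $j$. Thus
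\[n(S,\Lambda_{2S})\leq\sum_{k=1}^{\ell}H\bigl(S(Q^k+x_k)\bigr)+\sum_{j\geq1}\frac{n(2^{-j}S,\Lambda_{2S})}{50\cdot8^j}.\]
Lemma \ref{square} and \eqref{doubling} give $\kappa(S)\leq\ell b+\kappa(S)/2$, so $\kappa(S)\leq2\ell b$. This proves that $\kappa$ is bounded. Finally, if $m\leq S<2m$, then $n(m,\Lambda_{3m/2})\leq n(S/2,\Lambda_{2S})$, and \eqref{cover} applies.
\end{proof}

\section{Folding}\label{s3}

For an integer $L\geq20$, let $G_L$ be the group of maps $x\mapsto i^kx+2Lw$ with $w\in\Z^2$. Its elements are translations or rotations about points of $L\Z^2$, which we call \emph{centres}. There are three orbits of centres. They are represented by $0$, $L+iL$ and $L$, whose stabilizers have orders $4$, $4$ and $2$. Given $a\in(6.5,7)$, the \emph{hole} at a centre $p$ is $H_p:=p+\Lambda_a$. Let $\Omega_L$ be the complement of the interiors of the holes.

\begin{definition}[Patterns]
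An \emph{$L$-pattern} consists of a value of $a$, a set $\out\subset\Omega_L$, and, for each centre $p$, a non-empty finite family $\mathcal F_p$ of subsets of $H_p$, called \emph{fillings}. We require the following.
\begin{itemize}
\item For all $h\in G_L$, one has $h\out=\out$ and $h\mathcal F_p=\mathcal F_{h(p)}$.
\item Every choice of one filling per hole gives, together with $\out$, a curve system whose trace on $\Omega_L$ is $\out$. We call it a \emph{completion}. It meets each $\partial H_p$ at finitely many points and crosses $\partial H_p$ at each of them.
\end{itemize}
The pattern is \emph{$K$-bounded} if $n(1,z+\Lambda_{3/2})\leq K$ for every completion and every $z\in\Z^2$.
\end{definition}

The following deterministic statement is proved in Section \ref{s6}.

\begin{theoremI}[Closing theorem]\label{t3}
For every integer $K\geq1$ there is an integer $D$ such that every $K$-bounded $20$-pattern has a completion whose curves all have diameter at most $D$.
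\end{theoremI}

We will return from a folded input to the true one by means of the next lemma.

\begin{lemma}\label{jensen}
Let $X_1,\dots,X_q$ be independent, and let $\P[(X_1,\dots,X_q)\in A]=p$. Take independent variables $X_j^t$, for $1\leq t\leq n_j$, with $X_j^t$ distributed as $X_j$. Then
\[\P\bigl[(X_1^{t_1},\dots,X_q^{t_q})\in A\text{ for all }t_1,\dots,t_q\bigr]\geq p^{\,n_1\cdots n_q}.\]
\end{lemma}

\begin{proof}
Replace the coordinates by their copies one at a time. At step $j$, let $\xi$ be the conditional probability of the current event given all variables other than $X_j$. The step changes the probability of the event from $\E[\xi]$ to $\E[\xi^{n_j}]\geq\E[\xi]^{n_j}$.
\end{proof}

From now on, $F$ satisfies Assumption \ref{a1} and $\Gamma$ is its contour. Fix an odd integer $m\geq5$. For $z\in\Z^2$, call $mQ_z$ the \emph{cell} $z$, and $B_z:=m(z+\Lambda_{3/2})$ its \emph{block}. Let $X_z$ be the collection of the data in the cell $z$. The $X_z$ are i.i.d. The isometry $x\mapsto i^kx+mw$ permutes them according to $z\mapsto i^kz+w$, and applies to each of them a map that preserves its law. The \emph{window} of $z$ is the set of cells within $\ell^\infty$-distance $2$ of $z$.

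Call an event $\mathcal G$ \emph{$(m,K)$-good} if it is determined by the data in the window of $0$ and implies that
\begin{itemize}
\item $R_v\leq m-1$ for every unit square $Q_v$ meeting $B_0$, and
\item $n(m,B_0)\leq K$.
\end{itemize}
Under the first condition, the data in the window determine $\Gamma\cap B_0$. Moreover, $\Gamma$ in each cell of $B_0$ is determined by the data in that cell and its eight neighbours. Write $\mathcal G_z$ for the translate of $\mathcal G$ to the cell $z$.

\begin{proposition}\label{fold}
For every $K$ there is $D'$, and for every integer $\rho\geq1$ there is $c=c(K,\rho)>0$, with the following property. If $\mathcal G$ is $(m,K)$-good and $\P(\mathcal G)\geq1-10^{-4}$, then
\[\P\bigl(\mathcal G\cap\{\text{every curve of $\Gamma$ meeting $\Lambda_{\rho m}$ has diameter at most $D'm$}\}\bigr)\geq c.\]
\end{proposition}

\begin{proof}
We measure lengths in units of $m$, and let $G:=G_{20}$ act on the cells and on their data.

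\emph{Step 1: folded inputs.} The \emph{core} of a centre $p$ is the set of cells $z$ with $|z-p|_\infty\leq5$. Two distinct cells outside the cores that lie in the same $G$-orbit are at $\ell^\infty$-distance at least $6$. Indeed, a quarter turn about $p$ moves $z$ by $|z-p|_1$ in the $\ell^\infty$ norm, a half-turn moves it by $2|z-p|_\infty$, and a translation moves it by at least $40$. In particular, $G$ acts freely on these cells. Keep $X_z$ on one cell of each orbit, and extend it to a $G$-invariant input outside the cores.

A \emph{decoration} $g$ assigns to each centre $p$ an element $g_p\in G$ that maps to $p$ the representative $p_0\in\{0,\,20+20i,\,20\}$ of its orbit. There are at most four choices for each $g_p$. Complete the input by placing in the core of $p$ the image under $g_p$ of the data of $X$ in the core of $p_0$. Denote the result by $X^g$. Each of its values has the form
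\[X^g_z=\phi_z(X_{\pi(z)}),\]
where the law-preserving map $\phi_z$ and the cell $\pi(z)$ are deterministic given $g$.

A set of cells of $\ell^\infty$-diameter at most $5$ meets at most one core, and $\pi$ is injective on it. On every such set, $X^g$ therefore has the same law as $X$.

\emph{Step 2: closing the curves.} Whether $X^g$ satisfies $\mathcal G_z$ depends only on $z$ and on at most one $g_p$. Modulo translations by $40\Z^2$, there are at most $4\cdot40^2=6400$ such events. Hence, with probability at least $1/3$, the input $X^g$ satisfies $\mathcal G_z$ for all $g$ and all $z$. We work on this event.

Applying the local rule in each cell defines a set $\Gamma^g$. Being a curve system near a given cell, and being covariant there, are almost sure properties of a single window. They thus hold for $\Gamma^g$. The part of $\Gamma^g$ in $\Omega_{20}$ lies in cells at distance at least $7$ from the centres. It involves no core data, so it is $G$-invariant and does not depend on $g$. The part in $H_p$ depends on $g$ only through $g_p$. For all but finitely many $a$, the curves cross the boundaries of the holes wherever they meet them.

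We have obtained a $K$-bounded $20$-pattern whose completions are the sets $\Gamma^g$. By Theorem \ref{t3}, there is a decoration $g$ for which all curves of $\Gamma^g$ have diameter at most $D=D(K)$.

\emph{Step 3: types.} Let $Z:=\{z:|z|_\infty\leq\rho+D+10\}$, and let $Z^+$ be the union of the windows of its cells. On $\mathcal G_z$, at most $K$ components of $\Gamma\cap B_z$ have diameter at least $1$. Number them in the lexicographic order of their smallest points.

For $z,z'\in Z$ with $|z-z'|_\infty\leq1$, let $\tau(z,z')$ be the set of pairs $(j,j')$ such that component $j$ of $B_z$ meets component $j'$ of $B_{z'}$. We call $\tau$ the \emph{type} of the input. A \emph{chain} is a sequence $(z_t,j_t)$ with $(j_t,j_{t+1})\in\tau(z_t,z_{t+1})$ for all $t$. The type is \emph{short} if the first and last cells of every chain are within $\ell^\infty$-distance $D+3$.

A chain gives a connected subset of the curve system that meets its first and last blocks. The input $X^g$ found in Step 2 therefore has a short type. The number of types, and the number of restrictions of a decoration to the cores meeting $Z^+$, are bounded in terms of $(K,\rho)$. So there are a deterministic decoration $g$ and a deterministic short type $\tau$ such that, with probability at least $c_1(K,\rho)>0$, the input $X^g$ satisfies $\mathcal G_z$ for all $z\in Z$ and has type $\tau$. Call this event $A$.

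\emph{Step 4: unfolding.} The event $A$ is an intersection of events $A_{z,z'}$. Each of them concerns $X^g$ on the union $W$ of the windows of $z$ and $z'$, and $\pi$ is injective on $W$.

For each $y\in Z^+$, take an independent copy $X'_y$ of $X_{\pi(y)}$. The family $(\phi_y(X'_y))_{y\in Z^+}$ has the law of the true input. By Lemma \ref{jensen}, with probability at least $c:=c_1^{2^{|Z^+|}}$, the event $A$ occurs for every way of choosing one copy of each variable. For each $W$, some choice selects the copies $X'_y$ with $y\in W$, by injectivity. Hence all the events $A_{z,z'}$ hold for $(\phi_y(X'_y))$. With probability at least $c$, the true input thus satisfies $\mathcal G_z$ for all $z\in Z$ and has type $\tau$.

On this event, let a curve of $\Gamma$ meet a cell $z_0$ with $|z_0|_\infty\leq\rho$. Suppose that it reaches $\ell^\infty$-distance $D+5$ from $z_0$, and stop it when it first does so. In each successive cell that it visits, it lies in a numbered component of the corresponding block. This gives a chain whose ends are more than $D+3$ apart, which is impossible. The result follows with $D':=3(D+5)$.
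\end{proof}

\section{Derivation of the main results}\label{s4}

\begin{proof}[Proof of Theorem \ref{t1}]
Apply Proposition \ref{tight} to the contour. By Markov's inequality, there is $K=K(r,M)$ such that $\P[n(m,B_0)>K]\leq10^{-4}$ for all $m\geq2$. For odd $m\geq r+5$, the event $\{n(m,B_0)\leq K\}$ is $(m,K)$-good, up to a null set.

Let $D'$ be given by Proposition \ref{fold}. For large $n$, choose an odd $m$ with $\varepsilon n/4\leq D'm\leq\varepsilon n/2$, and take $\rho:=\lceil8D'/\varepsilon\rceil$, so that $\rho m\geq2n$. With probability at least $c(K,\rho)$, every curve meeting $\Lambda_{n+2}$ has diameter at most $\varepsilon n/2$. Lemma \ref{sea} gives the first assertion.

Let $A_s$ be the event that both $F$ and its complement contain a path crossing the annulus between $\partial\Lambda_s$ and $\partial\Lambda_{2s}$. Taking $\varepsilon=1/2$ gives $\P(A_s)\leq1-c$ for large $s$. For large $s$, the events $A_{4^ks}$, $k\geq0$, depend on disjoint sets of data and are independent. This proves \eqref{arm}, and letting $N\to\infty$ gives non-coexistence. All faces of a forest are unbounded, so all its trees are finite.
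\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{t2}]
Since $F$ is non-empty, $\P(F\cap\Lambda_{m/2}=\emptyset)\leq10^{-5}$ for large $m$. Suppose that, for such an odd $m$,
\begin{equation}\label{small}
(3m+2)^2\,\P(R_0\geq m)\leq\tfrac12\,10^{-4}.
\end{equation}
Let $\mathcal G$ be the event that $R_v\leq m-1$ for the $(3m+2)^2$ unit squares meeting $B_0$, that $n(m,B_0)\leq K$, and that $F$ meets $\Lambda_{m/2}$. This event is $(m,K)$-good. The variable $n(m,B_0)$ is finite, so $\P(\mathcal G)\geq1-10^{-4}$ for $K$ large enough.

By Proposition \ref{fold} with $\rho=1$, with positive probability $F$ meets $\Lambda_{m/2}$ and all curves meeting $\Lambda_m$ are bounded. Lemma \ref{sea} then provides a bounded component or a bounded face, contrary to the hypothesis. Thus \eqref{small} fails for all large odd $m$, and $\liminf n^2\P(R_0>n)\geq10^{-4}/18$.
\end{proof}

\section{Examples}\label{s5}

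\subsection*{Fewer symmetries}

The union of the horizontal lines of $\Z^2$ is invariant under the half-turn and under the reflections in both axes, and it has $N_2=\infty$. If each site is joined to its upper or its right neighbour according to a fair coin, one obtains a finite-range forest with $N_0=0$ that is symmetric about the diagonal. Neither of these symmetries can therefore replace the quarter turn.

\subsection*{Optimality of the exponent}

We construct the forest announced in Theorem \ref{t2}. Give each site a sequence of independent uniform labels. Give each edge the sum modulo $1$ of independent uniform labels on its two half-edges. Put $\ell_j:=10^{5j}$.

\emph{Nets.} Let $V_0:=\Z^2$. To obtain $V_{j+1}$, examine the points of $V_j$ in increasing order of a fresh label, and keep a point unless a previously kept point lies at distance less than $\ell_{j+1}$. This is well defined, because decreasing chains of nearby points are almost surely finite. The set $V_j$ is $\ell_j$-separated, and every point of the plane is within distance $2\ell_j$ of it.

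\emph{Clumps.} We build nested partitions of $\Z^2$ into connected sets, called $j$-clumps. Each $j$-clump contains exactly one point of $V_j$ and lies within distance $3\ell_j$ of it. The $0$-clumps are the singletons.

Given the $j$-clumps, let $C_w$ be the Voronoi cell of $w\in V_{j+1}$. It is convex, contains the disc of radius $\ell_{j+1}/2$ about $w$, and lies in the disc of radius $2\ell_{j+1}$. The \emph{seed} of $w$ is the connected component of $w$ in the union of the $j$-clumps contained in the interior of $C_w$. Attach the remaining $j$-clumps in rounds. In each round, every unattached clump adjacent to an attached one joins the owner of such a neighbour, ties being broken by the labels of the owners.

At most $10^4$ rounds are needed. Indeed, let $x\in C_w$, and let $y:=x+20\cdot10^{-5}(w-x)$. By convexity, $C_w$ contains the disc of radius $10\ell_j$ about each point of $[y,w]$. A lattice path staying within distance $2$ of this segment meets only clumps contained in the interior of $C_w$. Hence the seed comes within $42\ell_j$ of $x$. A direct lattice path from a site $x$ to the seed meets at most $95^2$ clumps, because $V_j$ is $\ell_j$-separated.

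The resulting $(j+1)$-clump of $w$ lies within distance $2\ell_{j+1}+7\cdot10^4\ell_j\leq3\ell_{j+1}$ of $w$, as required. Its diameter is at least $\ell_{j+1}/2$.

\emph{The forest.} Inside each $(j+1)$-clump, contract the $j$-clumps and take the minimal spanning tree of the resulting multigraph for the edge labels. Let $F$ be the union of all these edges over all $j$. It is a forest in which every clump spans a tree, so $N_0=0$. The construction satisfies Assumption \ref{a1}.

Call an edge \emph{pending at level $j$} if it joins two distinct $j$-clumps and has the smallest label among the edges between them. An edge that is not pending has its status settled by the first $j$ levels. Either it lies inside a $j$-clump, or it has a cheaper parallel edge and is never chosen. Each $j$-clump has boundedly many neighbours, so by translation invariance a given edge is pending with probability at most $C\ell_j^{-2}$.

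A given point starts a decreasing chain of $t$ steps in the construction of a net with probability at most $C^t/t!$. For $t=\lceil\log n\rceil$ and large $n$, this is less than $n^{-10}$. Take the largest $j$ with $C'\ell_j\log n\leq n$, where $C'$ is a large constant. Except with probability $n^{-7}$, no such chain starts in $\Lambda_n$ at any of the first $j$ levels. The data in $\Lambda_n$ then determine these levels within distance $10\ell_j$ of the origin. Therefore
\[\P(R_0>n)\leq C\ell_j^{-2}+n^{-7}\leq Cn^{-2}(\log n)^2 .\]
This completes the proof of Theorem \ref{t2}.

\section{Proof of the closing theorem}\label{s6}

This section is deterministic, and all patterns are $K$-bounded. Denote by $A$, $B$ and $C$ the orbits of the centres $0$, $L+iL$ and $L$. The quotient $\R^2/G_L$ is a sphere with three cone points. The group acts freely on $\Omega_L$, and $\Omega_L/G_L$ is a sphere with three holes.

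\begin{lemma}\label{diam}
Let $\gamma$ be an arc or a closed curve whose translates by $P\Z^2$ are pairwise disjoint subsets of a completion. Then $\operatorname{diam}\gamma\leq4KP^2$.
\end{lemma}

\begin{proof}
If $\operatorname{diam}\gamma\geq2t$, then $\gamma$ contains $t$ disjoint arcs of diameter $1$, as one sees by projecting onto a diameter. Each of them lies in some $z+\Lambda_{3/2}$. After translating them by $P\Z^2$, only $P^2$ values of $z$ are needed. Hence $t\leq KP^2$.
\end{proof}

An arc that is a component of $\out$ is \emph{returning} if both its ends lie on the same hole, and is a \emph{link} otherwise.

\begin{lemma}\label{pants}
Every component of $\out$ is compact. A returning arc, together with a piece of the boundary of its hole, bounds a disc in $\Omega_L$. A link between two holes of the same orbit projects to an arc that separates the other two holes of the quotient.
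\end{lemma}

\begin{proof}
The projection of $\out$ is a finite union of disjoint arcs and closed curves. Arcs lift to arcs. A closed curve has at most one cone point on one of its sides, so its lifts are closed.

An arc with both ends on the same hole of the quotient cuts $\Omega_L/G_L$ into two pieces. If one piece contains neither of the other holes, then it is a disc. It lifts homeomorphically, and the lifts of the arc are returning. Otherwise each piece contains exactly one other hole. The ends of a lift then lie on holes that differ by a non-trivial rotation about another centre, so the lift is a link.
\end{proof}

\begin{definition}[Ports and corners]
The \emph{ports} of a hole are the ends of links on it. A hole without ports is \emph{empty}. A \emph{corner} is the gap between two cyclically consecutive ports.
\end{definition}

By Lemma \ref{pants}, a hole together with the discs cut off by its returning arcs is a closed topological disc. Its boundary carries the ports in their original cyclic order. Each filling, together with the returning arcs, therefore induces a non-crossing pairing of the ports. We say that the filling \emph{closes} a corner if it pairs the two ports bounding it. Every filling of a non-empty hole closes at least two corners. The set of corners closed by some filling is $G_L$-invariant, and we call these corners \emph{closable}.

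For an integer $\lambda\geq2$, the group $G_{\lambda L}$ acts freely on the holes whose centres are not in $\lambda L\Z^2$. Filling these holes $G_{\lambda L}$-equivariantly gives a $K$-bounded $\lambda L$-pattern, which we call a \emph{refinement}. Its completions are completions of the original pattern. Returning arcs of the remaining holes are unchanged.

\begin{definition}[Reducible patterns]
A pattern is \emph{reducible} if there are a centre $p$, a set $W$ of other centres within $\ell^\infty$-distance $50KL^2$ of $p$, and fillings of the holes of $W$, such that:
\begin{itemize}
\item the set $W$ and these fillings are invariant under the stabilizer of $p$;
\item the curve leaving some port of $H_p$ comes back to $H_p$, meeting on its way only holes of $W$.
\end{itemize}
\end{definition}

By Lemma \ref{diam} with $P=2L$, a link has diameter at most $16KL^2$. The distance condition is thus met by any hole that is at most three links away from $H_p$. Let $k$ be the total number of ports of the three holes at $0$, $L+iL$ and $L$.

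\begin{lemma}\label{reduce}
A reducible pattern has a refinement with $\lambda=100KL+1$ and a strictly smaller value of $k$.
\end{lemma}

\begin{proof}
Since $\lambda$ is odd, $\lambda q-q\in2L\Z^2$ for every centre $q$. The three representative centres of the refinement thus lie in $A$, $B$ and $C$ respectively. After translating $p$ and $W$ by $\lambda p-p$, we may assume that $p$ is a centre of the refinement.

Since $\lambda L>100KL^2$, the set $W$ contains no centre of the refinement. For the same reason, an element of $G_{\lambda L}$ that maps a point of $W$ into $W$ must fix $p$. The given fillings therefore extend to a $G_{\lambda L}$-equivariant choice. No hole gains a port, and $H_p$ loses at least one.
\end{proof}

\begin{proposition}\label{irred}
A pattern that is not reducible has a completion that is invariant under $4L\Z^2$ and has only closed curves.
\end{proposition}

\begin{proof}
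\emph{Step 1: an empty hole of order four.} Suppose that the holes of $A$ or those of $B$ are empty. Translation by $L+iL$ exchanges these orbits, so we may assume that the holes of $A$ are empty. Take any refinement with $\lambda=2$. All its centres belong to $A$, so all its arcs are returning. By Lemma \ref{pants}, every completion has only closed curves, and we choose a periodic one.

From now on, the holes of $A$ and $B$ are non-empty.

\emph{Step 2: the quotient graph.} On the sphere, consider the graph whose vertices are the non-empty holes and whose edges are the projections of the links. It has $V\in\{2,3\}$ vertices.

We claim that it is connected. Suppose that some vertex carries only loops. Such a loop separates the other two holes, and at least one of them is non-empty. The edges at that hole can reach no other hole, so they are loops. These loops cannot separate the remaining two holes, which contradicts Lemma \ref{pants}. Every vertex therefore has an edge that is not a loop, and the claim follows since $V\leq3$.

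The complementary regions $\Phi$ of the graph are thus discs. Let $\deg\Phi$ be the number of corners of $\Phi$. Euler's formula gives
\begin{equation}\label{euler}
\sum_\Phi(\deg\Phi-2)=2(V-2).
\end{equation}
Mark one closable corner at each vertex, in an arbitrary way. We claim that
\begin{equation}\label{claim}
\text{a region containing no empty hole has at least two unmarked corners.}
\end{equation}

Suppose not. Lift the region homeomorphically to the plane. Its corners lie at holes $h_1,\dots,h_d$, in this order, and those at $h_2,\dots,h_d$ are marked. There is one mark per vertex, so $h_2,\dots,h_d$ lie in distinct orbits, and $d\leq4$. Follow the boundary of the region from $h_1$ until it first returns to $h_1$. At each hole met on the way, choose a filling that closes the marked corner. These holes lie in distinct orbits, and the stabilizer of $h_1$ acts freely on all other holes. The choice therefore extends invariantly under this stabilizer. The curve along the boundary of the region now returns to $h_1$, so the pattern is reducible. This proves \eqref{claim}.

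If $V=3$, then \eqref{euler} and \eqref{claim} allow at most two marks in total, whereas there are three. Hence $V=2$, and the hole $C$ is empty.

\emph{Step 3: the region around the empty hole.} Let $\Phi_0$ be the region containing $C$. By \eqref{euler} and \eqref{claim}, the other regions carry at most $2-\deg\Phi_0$ of the two marks. So $\deg\Phi_0\leq2$ and all corners of $\Phi_0$ are marked, however the marks were chosen.

If $\deg\Phi_0=1$, then $\Phi_0$ lifts to a bigon whose two closable corners lie on distinct holes, exchanged by a half-turn. Closing one of them returns a curve to the other hole, and the pattern is reducible.

Hence $\Phi_0$ has exactly two corners, one at $A$ and one at $B$. Since the marks were arbitrary, these are the only closable corners. By \eqref{euler} and \eqref{claim}, all other regions are bigons. The graph is therefore a single bundle of $s\geq1$ parallel edges from $A$ to $B$.

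In the plane, each non-empty hole has $4s$ ports. They form four bundles, separated by four \emph{wide} corners that the quarter turn permutes cyclically. Only wide corners are closable. The region $\Phi_0$ lifts to quadrilaterals, one around each empty hole, whose corners are wide and lie alternately on holes of $A$ and of $B$. Each side of a bundle is bordered by one of these quadrilaterals.

\emph{Step 4: no filling closes two consecutive wide corners.} Suppose that some filling does, say in the orbit $B$. The case of $A$ is symmetric. Take a quadrilateral with corners at $h_1,h_2,h_3,h_4$, where $h_1$ is in $A$. The holes $h_2$ and $h_4$ are the far ends of two consecutive bundles of $h_1$, so a quarter turn about $h_1$ maps $h_2$ to $h_4$.

At $h_2$, choose a rotation of the filling that closes both wide corners adjacent to the bundle coming from $h_1$. The hole $h_3$ is in $A$ and differs from $h_1$. Choose there a filling that closes the corner of the quadrilateral. Extend both choices by the rotations about $h_1$. The corners of the quadrilateral at $h_2$, $h_3$ and $h_4$ are now all closed, so the pattern is reducible. This is a contradiction.

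\emph{Step 5: conclusion.} Every filling of a non-empty hole closes at least two corners, so it closes exactly two opposite wide corners. The regions of a non-crossing pairing form a tree, whose leaves are the closed corners. Here this tree is a path, so the pairing is nested. Thus, for $1\leq j\leq s$, the $j$-th port on one side of a closed corner is paired with the $j$-th port on its other side.

Colour a quadrilateral black if its empty hole is centred in $L+2L\Z^2$, and white if it is centred in $iL+2L\Z^2$. Every quarter turn in $G_L$ exchanges the colours, so they alternate around each non-empty hole. In each such hole, choose a filling that closes the two black corners. Make these choices, and those in the empty holes, invariant under $2L\Z^2$.

Each bundle borders exactly one black quadrilateral. Its $j$-th link, counted from that side, continues into the $j$-th link of the next bundle around the same quadrilateral. The curve closes after four links. Curves that contain no link are closed by Lemma \ref{pants}.
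\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
In a $20$-pattern, each link has diameter at least $6$. The ports therefore start disjoint arcs of diameter $1$. The boundary of a hole meets at most $15^2$ unit squares, so $k\leq3\cdot15^2K$.

Apply Lemma \ref{reduce} as long as possible. After at most $675K$ steps, we reach a pattern that is not reducible, and whose parameter $L$ is bounded in terms of $K$. Proposition \ref{irred} gives a completion that is invariant under $4L\Z^2$ and has only closed curves. It is also a completion of the original pattern. By Lemma \ref{diam}, all its curves have diameter at most $64KL^2$.
\end{proof}

\begin{thebibliography}{MRV23}

\bibitem[AB99]{AB} M. Aizenman and A. Burchard, \emph{H\"older regularity and dimension bounds for random curves}, Duke Math. J. 99 (1999).

\bibitem[BG17]{BG} V. Beffara and D. Gayet, \emph{Percolation without FKG}, arXiv:1710.10644.

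\bibitem[CDL20]{CDL} D. Coupier, D. Dereudre and S. Le Stum, \emph{Absence of percolation for Poisson outdegree-one graphs}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).

\bibitem[Erd64]{Erdos} P. Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. 2 (1964).

\bibitem[GKR88]{GKR} A. Gandolfi, M. Keane and L. Russo, \emph{On the uniqueness of the infinite occupied cluster in dependent two-dimensional site percolation}, Ann. Probab. 16 (1988).

\bibitem[GS26]{GS} T. Garcia-Sanchez, \emph{Connected components and topological ends of stationary planar forests}, arXiv:2604.04672.

\bibitem[Har60]{Harris} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. 56 (1960).

\bibitem[HM09]{HM} O. H\"aggstr\"om and P. Mester, \emph{Some two-dimensional finite energy percolation processes}, Electron. Commun. Probab. 14 (2009).

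\bibitem[HP03]{HP} A. E. Holroyd and Y. Peres, \emph{Trees and matchings from point processes}, Electron. Commun. Probab. 8 (2003).

\bibitem[HSW17]{HSW} A. E. Holroyd, O. Schramm and D. B. Wilson, \emph{Finitary coloring}, Ann. Probab. 45 (2017).

\bibitem[KK26]{KK} F. R. Klausen and N. Kravitz, \emph{Half-plane non-coexistence without FKG}, arXiv:2602.12261.

\bibitem[KST23]{KST} L. K\"ohler-Schindler and V. Tassion, \emph{Crossing probabilities for planar percolation}, Duke Math. J. 172 (2023).

\bibitem[MRV23]{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler, \emph{The phase transition for planar Gaussian percolation models without FKG}, Ann. Probab. 51 (2023).

\bibitem[She05]{Sheffield} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
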